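\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\pc}{pc}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\UD}{UD}
\DeclareMathOperator{\diam}{diam}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\GBG}{\mathbb B}
\newcommand{\Graf}{\mathsf\Gamma}
\newcommand{\cP}{\mathcal P}
\newcommand{\EO}{\widehat{\mathcal G}}

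\begin{document}
\title[RAAG subgroups and quasi-isometries of special groups]{Right-angled Artin subgroups are quasi-isometry invariants of special groups and graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasi-isometric virtually compact special groups contain exactly the same right-angled Artin groups (RAAGs), and virtually retract onto exactly the same RAAGs. No restriction is placed on dimension or rank. The theorem applies to all graph braid groups and all right-angled Coxeter groups, and it answers a question of Genevois.

The invariant behind this result is the commutation graph of pure elements. We show that quasi-isometries preserve its finite induced subgraphs, and that these subgraphs are precisely the defining graphs of the RAAGs which occur as virtual retracts. For graph braid groups, the expanded core graph of An, Oh and Park therefore gives both a quasi-isometry invariant and a complete criterion for virtual retracts, in every rank. It follows that a RAAG is a virtual retract of some graph $n$-braid group if and only if its defining graph is $n$-colorable.
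\end{abstract}

\maketitle

\section{Introduction}

For a finite simplicial graph $\Lambda$, let $\bbA(\Lambda)$ be the associated right-angled Artin group (RAAG). A group is \emph{virtually compact special} if some finite-index subgroup is the fundamental group of a compact special cube complex \cite{HW08}. RAAGs and right-angled Coxeter groups are examples, and so is the braid group $\GBG_n(\Graf)$ of $n$ particles on a connected finite graph $\Graf$ \cite{CW04}. Two problems about these groups have been studied side by side: which RAAGs they contain, and when two of them are quasi-isometric.

On the first problem, Kim and Koberda \cite{KK13} introduced the extension graph $\Delta^e$, whose vertices are the conjugates of the standard generators of $\bbA(\Delta)$ and whose edges record commutation. Every finite induced subgraph of $\Delta^e$ defines a RAAG subgroup of $\bbA(\Delta)$. The converse holds in dimension two \cite{KK13} and fails in general \cite{CDK13}. Oh and Park \cite{OP26} carried this theory over to a class of hierarchically hyperbolic groups, using their \emph{expanded core graph}. An, Oh and Park \cite{AOP26} then described the expanded core graph of $\GBG_n(\Graf)$ in terms of cycles and tripods of $\Graf$, and obtained an embedding criterion when the rank is at most two.

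Work on the second problem relies mostly on quasiflats of top dimension \cite{BKS08,Hua17a,BHS21}; for graph $2$-braid groups, see \cite{Oh22,AO26}. There have been indications that the two problems are linked. Huang proved that quasi-isometries between RAAGs with finite outer automorphism groups preserve extension graphs \cite{Hua17b}, and Abbott, Genevois and Mart\'inez-Pedroza showed that quasi-isometries of RAAGs preserve maximal join subgroups \cite{AGM25}. Casals-Ruiz conjectured that if two RAAGs are quasi-isometric, then each defining graph embeds in the extension graph of the other \cite{CR16}. Genevois proved that containing $\bbF_2\times\bbF_2$ is a quasi-isometry invariant of compact special groups, and asked whether the same is true of $\bbF_2^{\,n}\times\mathbb Z^m$ \cite{Gen26}.

In this paper we show that it is true of every RAAG. We also determine which algebraic information the extension graph and the expanded core graph carry in arbitrary rank.

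\begin{convention}
For groups, $H<G$ means that $G$ has a subgroup isomorphic to $H$. We call $H$ a \emph{virtual retract} of $G$ if such a subgroup can be chosen to be a retract of a finite-index subgroup of $G$. For graphs, $\Lambda<\Omega$ means that $\Omega$ has an induced subgraph isomorphic to $\Lambda$. Defining graphs of RAAGs are finite and simplicial. We write $\EO_n(\Graf)$ for the expanded core graph of the legal-pair hierarchy of \cite{AOP26}, on any model of $\Graf$ that is sufficiently subdivided for $n\ge2$.
\end{convention}

\subsection{Main results}

\begin{theorem}[Quasi-isometry invariance, Theorem~\ref{Thm:Main}]\label{Thm:IntroMain}
Let $G$ and $G'$ be quasi-isometric virtually compact special groups. For every finite graph $\Lambda$,
\[\bbA(\Lambda)<G\qquad\Longleftrightarrow\qquad\bbA(\Lambda)<G'.\]
Moreover, $\bbA(\Lambda)$ is a virtual retract of $G$ if and only if it is a virtual retract of $G'$.
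\end{theorem}

The subgroups in the first assertion may be distorted, and their dimension may be smaller than the rank of $G$. The case $\bbA(\Lambda)=\bbF_2^{\,n}\times\mathbb Z^m$ answers Genevois's question.

Specialness cannot be replaced by cocompact cubulation or by hierarchical hyperbolicity. Certain arithmetic lattices in products of two trees are quasi-isometric to $\bbF_2\times\bbF_2$ but are commutative transitive \cite{RR05}, so they do not contain $\bbF_2\times\mathbb Z$. There is also no version for quasi-isometric embeddings: the RAAG of the hexagon embeds quasi-isometrically in $\bbF_2\times\bbF_2$ \cite{BBP26} without being a subgroup of it \cite{KK13}.

Our second result shows that the induced-subgraph criterion holds in every rank once subgroups are replaced by virtual retracts.

\begin{theorem}[Criterion in every rank, Theorem~\ref{Thm:Criterion}]\label{Thm:IntroCriterion}
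The group $\bbA(\Lambda)$ is a virtual retract of $\GBG_n(\Graf)$ if and only if $\Lambda<\EO_n(\Graf)$. It is a virtual retract of $\bbA(\Delta)$ if and only if $\Lambda<\Delta^e$.
\end{theorem}

Together, the two theorems show that a virtually compact special group quasi-isometric to a RAAG virtually retracts onto that RAAG. The conjecture of Casals-Ruiz is the case in which both groups are RAAGs; see Corollary~\ref{Cor:RAAG}. For graph braid groups we obtain the following.

\begin{corollary}[Expanded core graphs, Corollary~\ref{Cor:Core}]
If $\GBG_n(\Graf)$ and $\GBG_m(\Graf')$ are quasi-isometric, then $\EO_n(\Graf)$ and $\EO_m(\Graf')$ have the same finite induced subgraphs.
\end{corollary}

\begin{corollary}[Particle number, Corollary~\ref{Cor:Chromatic}]
The group $\bbA(\Lambda)$ is a virtual retract of $\GBG_n(\Graf)$ for some $\Graf$ if and only if $n\ge\chi(\Lambda)$.
\end{corollary}

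This is the analogue for virtual retracts of \cite[Question~3]{AOP26}. We do not address that question for arbitrary embeddings.

\subsection{The pure graph}

Let $G$ be the fundamental group of a compact special cube complex, embedded in a RAAG in the standard way. A nontrivial element is \emph{pure} if the support of its cyclic reduction is not a join. The \emph{pure graph} $\cP(G)$ has one vertex for each commensurability class of pure elements of $G$, and its edges record commutation. All of the results above come from the next two statements.

\begin{theorem}[Geometric invariance, Theorem~\ref{Thm:Pure}]\label{Thm:IntroPure}
If $G$ and $G'$ are quasi-isometric, then $\cP(G)$ and $\cP(G')$ have the same finite induced subgraphs.
\end{theorem}

\begin{theorem}[Algebraic meaning, Theorem~\ref{Thm:Retract}]
The group $\bbA(\Lambda)$ is a virtual retract of $G$ if and only if $\Lambda<\cP(G)$.
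\end{theorem}

The main external input is the theory of Morse quasiflats of Huang, Kleiner and Stadler \cite{HKS1,HKS2}. A maximal clique of $\cP(G)$ spans a periodic Morse flat, and they proved that a quasi-isometry carries it close to a Morse flat. The image is a product of lines, but these lines need not be periodic. Nor do they correspond one by one to the original axes, since a quasi-isometry can shear abelian factors.

We match axes with lines by counting the dimensions of coarse intersections. The matching sends commuting axes to orthogonal lines. The difficulty lies in the converse, because two orthogonal lines, each belonging to a Morse flat, need not belong to a common Morse flat. We overcome this by showing that images of periodic flats keep one feature of periodicity, which we call \emph{stability}: no new orthogonal direction appears when one passes to a limit along a coordinate line. This is Proposition~\ref{Prop:Stable}, and it is proved by taking limits of the quasi-isometry itself.

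\subsection{Further questions}

Our argument uses cubical geometry throughout, while the expanded core graph is defined more generally.

\begin{question}[Beyond special groups]
Does Theorem~\ref{Thm:IntroMain} hold for all hierarchically hyperbolic groups in the class $\Xi$ of \cite{OP26}?
\end{question}

\begin{question}[The reverse embedding]
If a virtually compact special group is quasi-isometric to $\bbA(\Lambda)$, does it virtually embed in $\bbA(\Lambda)$?
\end{question}

\subsection{Outline of the paper}
Section~\ref{Sec:Prelim} collects background. Section~\ref{Sec:Flats} describes Morse flats and their coarse intersections, and Section~\ref{Sec:QI} proves Theorem~\ref{Thm:IntroPure}. Section~\ref{Sec:Retracts} treats virtual retracts and deduces Theorem~\ref{Thm:IntroMain}. Section~\ref{Sec:GBG} contains the applications to graph braid groups and RAAGs.

\section{Preliminaries}\label{Sec:Prelim}

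\begin{convention}
Unless stated otherwise, $G$ is the fundamental group of a compact special cube complex with universal cover $X$. By \cite{HW08}, we may regard $G$ as a subgroup of a RAAG $A=\bbA(\Delta)$, and $X$ as a $G$-invariant convex subcomplex of the universal cover of the Salvetti complex. Each hyperplane has a \emph{label} in $V(\Delta)$, and crossing hyperplanes have distinct adjacent labels. We use the $\CAT(0)$ metric. The \emph{hull} of a set is its cubical convex hull. A set \emph{coarsely contains} another if a bounded neighborhood of the first contains the second. The same conventions apply to $G'$ and $X'$.
\end{convention}

We use standard facts about $\CAT(0)$ spaces \cite{BH99}, and about gates and parabolic subgroups \cite{Hua17a,Fio24}.

\subsection{Parabolic subgroups and pure elements}

For $S\subseteq V(\Delta)$, let $\lk S$ be the set of vertices outside $S$ that are adjacent to all of $S$. A nonempty $S$ is \emph{irreducible} if it does not span a nontrivial join. A \emph{parabolic subgroup} is one of the form $P=x\langle S\rangle x^{-1}$, and we put $P^\perp=x\langle\lk S\rangle x^{-1}$. Parabolic subgroups $P$ and $Q$ are \emph{orthogonal} if $Q\le P^\perp$; this relation is symmetric. Parabolic subgroups are closed under taking roots, and intersections of parabolic subgroups are parabolic. Thus every subset $M\subseteq A$ has a parabolic closure $\pc(M)$.

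For a vertex $x\in X$, let $X(x,S)$ be the convex subcomplex of $X$ spanned by its vertices in $x\langle S\rangle$. The group $G\cap P$ acts cocompactly on $X(x,S)$. If $S'\subseteq\lk S$, then
\[X(x,S\cup S')=X(x,S)\times X(x,S').\]
The subcomplex $R(P)=X(x,S\cup\lk S)$ depends only on $P$.

An element $g\ne1$ is \emph{pure} if $\pc(g)$ is conjugate to $\langle S\rangle$ with $S$ irreducible. By the centralizer theorem of Servatius \cite{Ser89}:
\begin{itemize}
\item every $g\neq1$ is uniquely a product of pure elements with pairwise orthogonal parabolic closures, called its \emph{pure factors};
\item two elements commute if and only if each pure factor of one commutes with each pure factor of the other;
\item two pure elements commute if and only if they have a common nontrivial power or have orthogonal parabolic closures.
\end{itemize}
The product decomposition above shows that each pure factor of an element of $G$ has a nontrivial power in $G$.

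\begin{definition}[Pure graph]
The vertices of $\cP(G)$ are the pure elements of $G$, where elements with a common nontrivial power are identified. Distinct vertices are adjacent if they commute.
\end{definition}

Cliques of $\cP(G)$ have at most $\dim X$ vertices. We need three further results. A subgroup is \emph{convex-cocompact} if it acts cocompactly on a convex subcomplex.

\begin{theorem}\label{Thm:Background}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{\cite[Theorem~6.16]{MO15}} If $H\le A$ and $\pc(H)$ is conjugate to $\langle S\rangle$ with $S$ irreducible, then $\pc(h)=\pc(H)$ for some $h\in H$.
\item \textup{\cite{HW08}} A local isometry from a compact connected cube complex to a Salvetti complex identifies its fundamental group with a virtual retract of the RAAG.
\item \textup{\cite[Theorem~A.1]{Rey23}} If $H,K\le G$ are convex-cocompact, then $HK$ is separable in $G$.
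\end{enumerate}
\end{theorem}

Given positive integers $c_v$, subdivide the circle labeled $v$ in the Salvetti complex of $\Lambda$ into $c_v$ edges. The subdivided complex maps to the original one by a local isometry. Hence, by (2),
\begin{equation}\label{Eq:Powers}
v\mapsto v^{c_v}\text{ embeds $\bbA(\Lambda)$ in itself as a virtual retract.}
\end{equation}

\subsection{Lines}

A \emph{line} is a bi-infinite geodesic in $X$, usually considered up to parallelism. A hyperplane \emph{cuts} a convex set if the set has points on both sides of it. A line moves away linearly from each hyperplane that cuts it. Such a hyperplane therefore cuts every convex set which coarsely contains the line. In particular, parallel flats are cut by the same hyperplanes.

Let $\supp\ell$ be the set of labels of the hyperplanes cutting $\ell$. We call $\ell$ \emph{irreducible} if $\supp\ell$ is. The line $\ell$ is parallel to a line in some $X(x,\supp\ell)$, and we set
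\[D(\ell)=x\langle\supp\ell\rangle x^{-1}.\]
This is the smallest parabolic subgroup whose orbits coarsely contain $\ell$. The orbits of $G\cap D(\ell)$ also coarsely contain $\ell$, so
\begin{equation}\label{Eq:Closure}
\pc\bigl(G\cap D(\ell)\bigr)=D(\ell).
\end{equation}
For $1\ne t\in G$, we write $\ell_t$ for an axis of $t$. Then $D(\ell_t)=\pc(t)$.

Lines $\ell$ and $m$ are \emph{orthogonal} if $D(\ell)$ and $D(m)$ are. Equivalently, every hyperplane cutting $\ell$ crosses every hyperplane cutting $m$. Pairwise orthogonal lines $\ell_1,\dots,\ell_k$ have parallel copies which span a flat
\begin{equation}\label{Eq:Product}
\ell_1\times\dots\times\ell_k\subseteq X(x,\supp\ell_1)\times\dots\times X(x,\supp\ell_k).
\end{equation}

\begin{lemma}[Thin hulls]\label{Lem:Thin}
Let $\ell$ be irreducible. Suppose that, for some $L$, every label in $\supp\ell$ occurs on every segment of $\ell$ of length $L$. Then there is $L'$ such that hyperplanes cutting $\ell$ at points more than $L'$ apart are disjoint, and $\ell$ coarsely contains its hull.
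\end{lemma}
\begin{proof}
Hyperplanes with equal or non-adjacent labels are disjoint, and the complement graph of $\supp\ell$ is connected. Two hyperplanes cutting $\ell$ far apart are therefore the ends of a sequence of hyperplanes, met in order along $\ell$, in which consecutive terms are disjoint. Such a sequence is nested, which gives $L'$.

Let $z$ be a vertex of the hull. Let $s$ be the first time at which $\ell$ meets a cutting hyperplane that has $z$ on its negative side. Every hyperplane cutting $\ell$ after time $s+L'$ also has $z$ on its negative side. Hence boundedly many hyperplanes separate $z$ from $\ell(s)$.
\end{proof}

In particular, pure elements generate convex-cocompact subgroups; compare \cite{Fio24}.

\subsection{Morse flats}

Huang, Kleiner and Stadler define Morse quasiflats by a homological condition in asymptotic cones. Since $G$ acts geometrically on $X$, their criterion for flats takes the form (1) below, which the reader may use as the definition.

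\begin{theorem}[Huang--Kleiner--Stadler]\label{Thm:HKS}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{\cite[\S1.4]{HKS1}} A flat $F\subseteq X$ is Morse if and only if no limit of $G$-translates of $F$ bounds a flat half-space.
\item \textup{\cite[\S1.5]{HKS2}} For every Morse flat $F\subseteq X$ and every $L$, there is $C$ with the following property. For each $(L,L)$-quasi-isometry $\phi\colon X\to X'$, the set $\phi(F)$ is within Hausdorff distance $C$ of a Morse flat of $X'$.
\end{enumerate}
\end{theorem}

We denote the flat in (2) by $\phi_*F$. It is unique up to parallelism.

\section{Morse flats as products of lines}\label{Sec:Flats}

In this section we express the Morse property and coarse intersections in terms of lines. The descriptions are in the spirit of the orthant theorems of \cite{Hua17a,HKS2}.

\subsection{Limits and stable lines}

\begin{definition}[Limits and stability]
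Let $\ell\subseteq X(x,\supp\ell)$ be a line. A \emph{limit} of $\ell$ is a line parallel to a limit of translates $g_n\ell$ with $g_n\in G\cap D(\ell)$. We call $\ell$ \emph{stable} if each of its limits $m$ is irreducible and satisfies
\[G\cap D(m)^\perp=G\cap D(\ell)^\perp.\]
\end{definition}

Every line is a limit of itself, and a limit of a limit of $\ell$ is a limit of $\ell$. If $m$ is a limit of $\ell$, then $D(m)\le D(\ell)$. The limits of the axis of a pure element $t$ are its translates under $G\cap\pc(t)$, so this axis is stable.

Two lines \emph{share an end} if they contain asymptotic rays. If $\ell_t$ shares an end with $\ell$, then a power of $t$, and hence $t$ itself, lies in $D(\ell)$. Translating $\ell$ by powers of $t$ then shows that
\begin{equation}\label{Eq:End}
\text{if $\ell_t$ shares an end with $\ell$, then $\ell_t$ is a limit of $\ell$.}
\end{equation}

\begin{lemma}[Structure of Morse flats]\label{Lem:Morse}
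\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every Morse flat is parallel to a product of pairwise orthogonal lines.
\item Such a product $\ell_1\times\dots\times\ell_k$ is Morse if and only if, for every choice of limits $m_i$ of $\ell_i$, each $m_i$ is irreducible and $G\cap\bigcap_iD(m_i)^\perp=\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A hyperplane cutting the flat $F$ meets it in an affine hyperplane. Sort these hyperplanes by the directions of their traces. Hyperplanes in different classes cross, so the label sets $S_1,\dots,S_p$ of the classes are disjoint and pairwise fully adjacent.

For a suitable vertex $x$, the flat $F$ lies in a neighborhood of $\prod_iX(x,S_i)$ whose radius depends only on $\dim X$. It is therefore parallel to a flat in this product, and we replace it by that flat. The projection to the $i$-th factor sends geodesics to geodesics of constant speed. It collapses every line parallel to the traces of the $i$-th class, so its image is a line $\ell_i$. Thus $F\subseteq\ell_1\times\dots\times\ell_p$. Equality holds because $F$ bounds no half-space.

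(2) The group $\prod_i(G\cap D(\ell_i))$ acts cocompactly on the right-hand side of \eqref{Eq:Product}. Hence the limits of $G$-translates of $\prod_i\ell_i$ are, up to $G$-translation and parallelism, the products $M=\prod_im_i$.

Suppose that some $m_i$ is reducible. Then it is parallel to a diagonal line in a product of two orthogonal lines, so a parallel copy of $M$ lies in a $(k+1)$-flat. The same conclusion holds if $G\cap\bigcap_iD(m_i)^\perp$ is nontrivial. In both cases $M$ bounds a half-space.

Conversely, assume the condition in (2), and suppose that some $M$ bounds a half-space. Choose such an $M$ with $\sum_i\#\supp m_i$ minimal. If a label of $m_i$ were absent from arbitrarily long segments, a further limit would have smaller support and would still bound a half-space. So Lemma~\ref{Lem:Thin} applies to every $m_i$, and $M$ coarsely contains its hull.

The half-space contains flats parallel to $M$ and arbitrarily far from it. They are cut by the same hyperplanes as $M$, and they are separated from $M$ by arbitrarily many hyperplanes. Each separating hyperplane crosses every hyperplane cutting $M$. Writing $S=\bigcup_i\supp m_i$, we see that the factor $X(y,\lk S)$ of $R(\prod_iD(m_i))$ is unbounded. By cocompactness, $G\cap\bigcap_iD(m_i)^\perp\ne\{1\}$, a contradiction.
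\end{proof}

We always replace a Morse flat by a parallel product as in \eqref{Eq:Product}, and we call the $\ell_i$ its \emph{coordinate lines}. Up to parallelism they are the only irreducible lines in the flat, so they are well defined.

\begin{corollary}[Completing stable lines]\label{Cor:Complete}
Any family of pairwise orthogonal stable lines can be enlarged, by adding axes of pure elements, to the family of coordinate lines of a Morse flat.
\end{corollary}
\begin{proof}
As long as $G\cap\bigcap_iD(\ell_i)^\perp$ is nontrivial, it contains a pure element, and we add its axis. The process stops after at most $\dim X$ steps. All the lines are stable, so Lemma~\ref{Lem:Morse}(2) applies.
\end{proof}

In particular, the axes of a maximal clique $\sigma$ of $\cP(G)$ span a Morse flat $F_\sigma$, as was already shown in \cite{HKS1}. Representatives of the vertices of $\sigma$ generate a group $Z_\sigma\le G$ which acts cocompactly on $F_\sigma$ by translations.

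\subsection{Coarse intersections}

A set $K$ is the \emph{coarse intersection} of finitely many sets if, for all large $r$, it is at finite Hausdorff distance from the intersection of their $r$-neighborhoods. Quasi-isometries preserve coarse intersections.

\begin{lemma}[Intersections of Morse flats]\label{Lem:Intersection}
Let $F=\prod_i\ell_i$ and $\widetilde F=\prod_jm_j$ be Morse flats. Let $I_i\subseteq\ell_i$ be the union of $\ell_i(0)$ and those halves of $\ell_i$ that are asymptotic to a half of some $m_j$. Then $\prod_iI_i$ is the coarse intersection of $F$ and $\widetilde F$. If $I_i=\ell_i$, then $\ell_i$ is parallel to some $m_j$.
\end{lemma}
\begin{proof}
We begin with an observation about a half $\rho$ of a coordinate line. Let $T$ be the set of labels that occur infinitely often on $\rho$. Then $\rho$ is coarsely contained in some $C=X(x,T)$, and all but finitely many hyperplanes cutting $\rho$ cut $C$. We claim that $T$ is irreducible. Otherwise $C=C_1\times C_2$, and $\rho$ is asymptotic to a ray of $C$ with positive speed in both factors. A limit taken along $\rho$ is then reducible, contrary to Lemma~\ref{Lem:Morse}(2).

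By convexity, $\widetilde F$ coarsely contains $\prod_iI_i$. For the reverse inclusion, suppose that $y_n\in F$ and $\tilde y_n\in\widetilde F$ are at distance at most $r$, and that the $i$-th coordinate $s_n$ of $y_n$ tends to $+\infty$. We must show that the positive half $\rho$ of $\ell_i$ lies in $I_i$.

Take $T$ and $C$ as above. A hyperplane cutting $\rho$ sufficiently far out separates the $r$-ball about $y_1$ from the $r$-ball about $y_n$ for large $n$, so it cuts $\widetilde F$. Since $T$ is irreducible, $T\subseteq\supp m_j$ for a single $j$. Let $t_n$ be the $j$-th coordinate of $\tilde y_n$, and let $\pi$ be the projection to $C$. The other coordinate lines of the two flats have no label in $T$. Hence the points
\[\ell_i(s_n),\qquad \pi(y_n),\qquad\pi(\tilde y_n),\qquad\pi(m_j(t_n))\]
are at bounded distance from one another. After passing to a subsequence and reorienting $m_j$, we have $t_n\to+\infty$. All but finitely many hyperplanes cutting $\rho$ then cut the positive half $\tilde\rho$ of $m_j$.

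Consider the hyperplanes that cut $\tilde\rho$ but not $C$. Finitely many of them separate $m_j(0)$ from $C$. Each of the others separates a tail of $\tilde\rho$ from $C$. It therefore crosses hyperplanes of every label in $T$, and its own label lies in $\lk T$. By the first paragraph, applied to $\tilde\rho$, there are only finitely many of these as well. Thus $C$ coarsely contains $\tilde\rho$, and $d(\ell_i(s_n),m_j(t_n))$ is bounded. By convexity, $\rho$ and $\tilde\rho$ are asymptotic.

Finally, if $I_i=\ell_i$, then $\ell_i$ is parallel to an irreducible line of $\widetilde F$, and hence to a coordinate line.
\end{proof}

\section{Quasi-isometry invariance of the pure graph}\label{Sec:QI}

Fix a quasi-isometry $\phi\colon X\to X'$. We may assume that it takes vertices to vertices.

\subsection{Tidy families}

\begin{definition}[Tidy family]
A finite family $(F_i)_{i\in I}$ of Morse flats is \emph{tidy} if any two of their coordinate lines that share an end are parallel. The \emph{pattern} of a line is the set of $i\in I$ for which it is a coordinate line of $F_i$.
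\end{definition}

Axes that share an end belong to elements with a common nontrivial power. So every finite family of flats of the form $F_\sigma$ is tidy.

\begin{lemma}[Counting lines]\label{Lem:Tidy}
If $(F_i)_{i\in I}$ is tidy, then so is $(\phi_*F_i)_{i\in I}$. For every nonempty $J\subseteq I$, the two families have the same number of lines with pattern $J$.
\end{lemma}
\begin{proof}
A space $\mathbb R^a\times[0,\infty)^b$ is quasi-isometric to $\mathbb R^c$ only if $b=0$ and $a=c$, as one sees from asymptotic cones. By Lemma~\ref{Lem:Intersection}, a family is tidy exactly when all of its pairwise coarse intersections are quasi-isometric to Euclidean spaces. This proves the first assertion.

In a tidy family, the coarse intersection of the $F_i$ with $i\in J$ is a flat, and its dimension is the number of lines whose pattern contains $J$. These numbers are preserved by $\phi$. The second assertion follows by inclusion--exclusion.
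\end{proof}

A \emph{coordinate subflat} of a Morse flat is one spanned by some of its coordinate lines.

\begin{lemma}[Uniform control of parallel subflats]\label{Lem:Uniform}
Let $\sigma$ be a maximal clique. Suppose that $(F_\sigma,F)$ is tidy, and let the coordinate subflat $E\subseteq F_\sigma$ be its coarse intersection. Then there are a coordinate subflat $E'$ of $\phi_*F_\sigma$ and a constant $C$ such that, for every $a\in Z_\sigma$, the set $\phi(aE)$ is within Hausdorff distance $C$ of a translate of $E'$ in $\phi_*F_\sigma$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:Tidy}, $\phi(E)$ is at finite distance from a coordinate subflat $E'$. The maps $\phi\circ a$ have the same quasi-isometry constants. By Theorem~\ref{Thm:HKS}(2), the sets $\phi(aF)$ are therefore uniformly close to flats $F'_a$. For a large $r$ independent of $a$, the set
\[Y_a=\{y\in\phi_*F_\sigma\mid d(y,F'_a)\le r\}\]
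is at uniformly bounded Hausdorff distance from $\phi(aE)$.

The set $Y_a$ is closed and convex, and it is at finite Hausdorff distance from $E'$. Hence $Y_a=E'\times B_a$ with $B_a$ bounded and convex. It contains a Euclidean cube of dimension $\dim E+1$ and side $\diam B_a$, and it is uniformly quasi-isometric to $E$. Comparing volumes gives a bound on $\diam B_a$ that is independent of $a$.
\end{proof}

\subsection{Images of periodic flats}

\begin{proposition}[Stability of images]\label{Prop:Stable}
For every maximal clique $\sigma$ of $\cP(G)$, the coordinate lines of $\phi_*F_\sigma$ are stable.
\end{proposition}
\begin{proof}
Let $\ell$ be a coordinate line of $F'=\phi_*F_\sigma$, and put $D=D(\ell)$. The limits of $\ell$ are irreducible by Lemma~\ref{Lem:Morse}(2). Suppose that some limit $m$ satisfies $G'\cap D(m)^\perp\supsetneq G'\cap D^\perp$, and choose such an $m$ with $\#\supp m$ minimal. Every limit $m_1$ of $m$ then has $D(m_1)=D(m)$, so $m$ is stable. Passing to a power of a pure factor, we find a pure element
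\[e\in G'\cap D(m)^\perp\qquad\text{with}\qquad e\notin D^\perp.\]
We also have $e\notin D$. Otherwise $\ell_e$ would be orthogonal both to $m$ and to the other coordinate lines of $F'$, contrary to Lemma~\ref{Lem:Morse}(2). Since $e$ is pure, it follows that
\begin{equation}\label{Eq:e}
e\notin D\times D^\perp.
\end{equation}
By Corollary~\ref{Cor:Complete}, there is a Morse flat $F_1'\subseteq X'$ with $m$ and $\ell_e$ among its coordinate lines.

\smallskip
\noindent\emph{A limit quasi-isometry.}
Choose $g_n\in G'\cap D$ such that $g_n\ell$ converges to a line parallel to $m$. Then $g_nF'$ converges to a flat $F'_\infty$, obtained from $F'$ by replacing $\ell$ with $m$. Fix a vertex $o\in X$. Since $Z_\sigma$ acts cocompactly on $F_\sigma$, there are $a_n\in Z_\sigma$ for which the points $g_n\phi(a_no)$ stay bounded. Along a subsequence, the maps $g_n\circ\phi\circ a_n$ converge pointwise on vertices to a quasi-isometry $\psi\colon X\to X'$. We have $\psi_*F_\sigma=F'_\infty$.

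Apply Theorem~\ref{Thm:HKS}(2) to a quasi-inverse of $\psi$. This gives a Morse flat $F_1\subseteq X$ with $\psi_*F_1=F_1'$.

\smallskip
\noindent\emph{Straightening $F_1$.}
Let $\sigma_0$ be the set of $t\in\sigma$ for which $\ell_t$ shares an end with a coordinate line $m_t$ of $F_1$. By the last assertion of Lemma~\ref{Lem:Intersection}, the line $m_t$ is unique and $t\mapsto m_t$ is injective. Let $F_2$ be obtained from $F_1$ by replacing each $m_t$ with $\ell_t$. It is Morse, by \eqref{Eq:End} and Lemma~\ref{Lem:Morse}(2). Lemma~\ref{Lem:Intersection} gives the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The pair $(F_\sigma,F_2)$ is tidy, and its coarse intersection is the subflat $E$ spanned by $\sigma_0$.
\item The flat $E$ coarsely contains the coarse intersection of $F_\sigma$ and $F_1$.
\item The coarse intersection of $F_1$ and $F_2$ is a product of $\dim F_1$ lines and rays.
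\end{enumerate}

\smallskip
\noindent\emph{Locating $\psi(F_2)$.}
By (a), Lemma~\ref{Lem:Uniform} gives a coordinate subflat $E'$ of $F'$ such that each $\phi(a_nE)$ is uniformly close to a translate of $E'$. In the limit, $\psi(E)$ is at finite distance from the corresponding coordinate subflat of $F'_\infty$. Now $m$ is a coordinate line of both $F'_\infty$ and $F'_1$, so (b) shows that $\psi(E)$ coarsely contains $m$. Hence $\ell$ is one of the lines spanning $E'$.

It follows that $\ell$ is a coordinate line of $\phi_*(a_nF_2)$ for every $n$, so these flats lie in $R(D)$. By Theorem~\ref{Thm:HKS}(2), the sets $\phi(a_nF_2)$ lie in one bounded neighborhood of $R(D)$. The elements $g_n$ preserve $R(D)$. Therefore $R(D)$ coarsely contains $\psi(F_2)$.

On the other hand, (c) shows that the coarse intersection of $F_1'$ and $\psi_*F_2$ has volume growth of degree $\dim F_1'$. By Lemma~\ref{Lem:Intersection}, it contains a half of every coordinate line of $F_1'$. Thus $R(D)$ coarsely contains a half of $\ell_e$. A nontrivial power of $e$, and hence $e$ itself, then lies in $D\times D^\perp$. This contradicts \eqref{Eq:e}.
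\end{proof}

\subsection{Finite induced subgraphs}

\begin{theorem}[Geometric invariance]\label{Thm:Pure}
If $G$ and $G'$ are quasi-isometric, then $\Omega<\cP(G')$ for every finite induced subgraph $\Omega$ of $\cP(G)$.
\end{theorem}
\begin{proof}
For $t\in\Omega$, let $C(t)$ be the intersection of all maximal cliques of $\cP(G)$ that contain $t$. Since cliques are finite, there is a finite set $\Sigma$ of maximal cliques such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item each $t\in\Omega$ lies in a member of $\Sigma$, and the members containing $t$ intersect in $C(t)$;
\item every clique contained in $\bigcup_{t\in\Omega}C(t)$ lies in a member of $\Sigma$.
\end{enumerate}
Let $\mathcal L$ be the set of coordinate lines of the flats $\phi_*F_\sigma$ with $\sigma\in\Sigma$. These lines are stable by Proposition~\ref{Prop:Stable}. Lemma~\ref{Lem:Tidy} provides a bijection
\[\beta\colon\bigcup_{\sigma\in\Sigma}\sigma\longrightarrow\mathcal L\]
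which preserves patterns. We claim that distinct $s,t\in\Omega$ are adjacent if and only if $\beta(s)$ and $\beta(t)$ are orthogonal.

If $s$ and $t$ are adjacent, then by (ii) they lie in some $\sigma\in\Sigma$. So $\beta(s)$ and $\beta(t)$ are distinct coordinate lines of $\phi_*F_\sigma$, and they are orthogonal.

Conversely, suppose that $\beta(s)$ and $\beta(t)$ are orthogonal. Choose a maximal pairwise orthogonal subset $\mathcal M\subseteq\mathcal L$ containing both. By Corollary~\ref{Cor:Complete}, we can add axes of pure elements to $\mathcal M$ to obtain a Morse flat $F_0'$.

We check that no added axis $\ell_e$ shares an end with a line $\ell\in\mathcal L$. If one did, then \eqref{Eq:End} and the stability of $\ell$ would give $G'\cap\pc(e)^\perp\le D(\ell)^\perp$. For each $m\in\mathcal M$ we would get $G'\cap D(m)\le D(\ell)^\perp$, and hence $D(m)\le D(\ell)^\perp$ by \eqref{Eq:Closure}. This contradicts the maximality of $\mathcal M$.

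The family consisting of $F_0'$ and the flats $\phi_*F_\sigma$ is therefore tidy. Apply Lemma~\ref{Lem:Tidy} to it and to a quasi-inverse of $\phi$. We obtain a Morse flat $F_0\subseteq X$ with coordinate lines $\ell_{s_1}$ and $\ell_{t_1}$, where $s_1$ lies in exactly the same members of $\Sigma$ as $s$, and $t_1$ in exactly the same members as $t$. By (i), $s_1\in C(s)$ and $t_1\in C(t)$. The vertices $s_1$ and $t_1$ are equal or adjacent, so by (ii) some $\sigma\in\Sigma$ contains both. This clique contains $s$ and $t$, which proves the claim.

It remains to replace lines by elements. For $\ell\in\mathcal L$, Theorem~\ref{Thm:Background}(1) and \eqref{Eq:Closure} give a pure element $h_\ell\in G'$ with $\pc(h_\ell)=D(\ell)$. If $G'\cap D(\ell)$ is cyclic, then its axis is the only line $m$ with $D(m)=D(\ell)$. Otherwise $G'\cap D(\ell)$ is not virtually cyclic, being torsion-free, while the centralizer of $h_\ell$ in it is cyclic. In that case the conjugates of $h_\ell$ in this group give infinitely many vertices of $\cP(G')$ with parabolic closure $D(\ell)$.

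We may thus choose the $h_\ell$ to represent distinct vertices. Two of them are adjacent exactly when the corresponding lines are orthogonal. By the claim, $t\mapsto h_{\beta(t)}$ embeds $\Omega$ in $\cP(G')$ as an induced subgraph.
\end{proof}

\section{RAAG subgroups and virtual retracts}\label{Sec:Retracts}

\subsection{Virtual retracts}

It is known that large powers of finitely many independent pure elements generate a RAAG \cite{KK13,OP26}. We show that this subgroup can be taken to be a virtual retract, and that every RAAG which is a virtual retract is accounted for in this way.

\begin{theorem}[Algebraic meaning of the pure graph]\label{Thm:Retract}
The group $\bbA(\Lambda)$ is a virtual retract of $G$ if and only if $\Lambda<\cP(G)$.
\end{theorem}
\begin{proof}
\emph{Forward implication.}
Let $r\colon G_0\to\bbA(\Lambda)$ be a retraction, where $\bbA(\Lambda)\le G_0$ and $G_0$ has finite index in $G$. There are $N>0$ and a finite set $T\subseteq G_0$ of pure elements, representing distinct vertices of $\cP(G)$, such that
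\[v^N=\prod_{t\in T}t^{a_{vt}}\]
is the decomposition into pure factors for every generator $v$. Let $b_{tw}$ be the exponent sum of the generator $w$ in $r(t)$. Since $r(v)=v$, the matrix product $(a_{vt})(b_{tw})$ is $N$ times the identity. By the Cauchy--Binet formula, the two matrices have nonzero maximal minors on a common subset of $T$. Hence there are an injection $v\mapsto t_v\in T$ and a permutation $\theta$ of $V(\Lambda)$ with
\[a_{v,t_v}\ne0\qquad\text{and}\qquad b_{t_v,\theta(v)}\ne0\qquad\text{for all }v.\]

The element $t_v$ commutes with everything that commutes with $v$. So $r(t_v)$ centralizes the closed star $\st(v)$. It therefore lies in the free abelian group generated by the vertices $u$ with $\st(u)\supseteq\st(v)$. Since $\theta(v)$ occurs in $r(t_v)$, we get $\st(\theta(v))\supseteq\st(v)$. Going around the cycles of $\theta$ gives $\st(\theta(v))=\st(v)$.

If $v$ and $w$ commute, then so do $t_v$ and $t_w$. If $t_v$ and $t_w$ commute, then so do $r(t_v)$ and $r(t_w)$. In $\bbA(\Lambda)$, these two elements have nontrivial powers of $\theta(v)$ and $\theta(w)$ among their pure factors. Hence $\theta(v)$ and $\theta(w)$ commute, and so do $v$ and $w$. Thus $v\mapsto t_v$ is an induced embedding.

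\smallskip
\noindent\emph{Reverse implication.}
Let the pure elements $t_v$, for $v\in V(\Lambda)$, span an induced copy of $\Lambda$. Choose a combinatorial axis $\alpha_v$ of $t_v$, an edge path $p_v$ from a base vertex to $\alpha_v$, and a hyperplane $W_v$ cutting $\alpha_v$. The hyperplanes $W_v^a=t_v^aW_v$ are nested. We call the side of $W_v^a$ containing the forward end of $\alpha_v$ positive.

For $v\ne w$, only finitely many hyperplanes cut both $\alpha_v$ and $\alpha_w$. Otherwise the gate projection between their hulls would be unbounded, and Lemma~\ref{Lem:Thin} would force the axes to share an end. So for large $a$, the negative side of $W_v^a$ contains every path $p_w$ and every axis $\alpha_w$ with $w\ne v$. For large $a$ and $b$, it follows that $W_v^a$ and $W_w^b$ cross if and only if their positive sides meet.

Suppose that $W_v^a$ and $W_w^a$ cross for arbitrarily large $a$. Then $W_v^a$ and $W_w^b$ cross for all large $a$ and $b$. By Lemma~\ref{Lem:Thin}, every hyperplane cutting a distant tail of $\alpha_v$ lies between two of these $W_v^a$, and similarly for $w$. The hyperplanes of the two tails therefore cross one another, so $\pc(t_v)$ and $\pc(t_w)$ are orthogonal. We may thus fix a large $a$ such that the hyperplanes $U_v=W_v^a$ and $U_w=W_w^a$ are disjoint whenever $v$ and $w$ are distinct and non-adjacent.

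There is a finite-index subgroup $G_0\le G$ such that, for all $v\neq w$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item no hyperplane in $G_0U_v$ crosses $U_w$, unless $v$ and $w$ are adjacent;
\item no hyperplane in $G_0U_v$ meets $\alpha_w$, $p_w$ or $p_v$;
\item every hyperplane in $G_0U_v$ that cuts $\alpha_v$ lies in $\langle t_v\rangle U_v$.
\end{enumerate}
Indeed, by cocompactness each condition asks $G_0$ to avoid finitely many double cosets $Hg\Stab(U_v)$ that do not contain $1$, where $H$ is a hyperplane stabilizer, a group $\langle t_u\rangle$, or trivial. These double cosets are separable by Theorem~\ref{Thm:Background}(3).

Give the label $v$ to each edge of $X$ dual to a hyperplane in $G_0U_v$, with the orientation inherited from the Salvetti complex. Give all other edges the label $1$. This is well defined by (b). By (a), the boundary of every square reads a trivial element of $\bbA(\Lambda)$. Reading labels along paths therefore defines a homomorphism $\rho\colon G_0\to\bbA(\Lambda)$.

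Choose $N>0$ with every $t_v^N\in G_0$. By (b) and (c), $\rho(t_v^N)=v^{c_v}$ with $c_v\ne0$. By \eqref{Eq:Powers}, the group $B=\langle v^{c_v}\mid v\in V(\Lambda)\rangle$ is a copy of $\bbA(\Lambda)$, and there is a retraction $q\colon A_0\to B$ from a finite-index subgroup $A_0\le\bbA(\Lambda)$. The assignment $v^{c_v}\mapsto t_v^N$ defines a homomorphism $\iota\colon B\to G_0$ with $\rho\iota=\mathrm{id}_B$. Then $\iota q\rho$ retracts the finite-index subgroup $\rho^{-1}(A_0)$ onto $\iota(B)\cong\bbA(\Lambda)$.
\end{proof}

\subsection{Proof of the main theorem}

The next lemma is the reduction to an intermediate RAAG, due to Kim and Koberda \cite{KK13}; see also \cite{OP26}.

\begin{lemma}\label{Lem:Intermediate}
If $\bbA(\Lambda)<G$, then $\bbA(\Lambda)<\bbA(\Omega)$ for some finite induced subgraph $\Omega$ of $\cP(G)$.
\end{lemma}
\begin{proof}
Write $v^N=\prod_{t\in T}t^{a_{vt}}$ as in the preceding proof, and let $\Omega$ be the subgraph spanned by $T$. Commuting elements have commuting pure factors, so $v\mapsto\prod_tt^{a_{vt}}$ defines a homomorphism $\bbA(\Lambda)\to\bbA(\Omega)$. Its composition with the natural map $\bbA(\Omega)\to G$ is $v\mapsto v^N$, which is injective by \eqref{Eq:Powers}.
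\end{proof}

\begin{theorem}[Quasi-isometry invariance]\label{Thm:Main}
Quasi-isometric virtually compact special groups have the same RAAGs as subgroups, and the same RAAGs as virtual retracts.
\end{theorem}
\begin{proof}
By \eqref{Eq:Powers}, neither class of RAAGs changes when we pass to a finite-index subgroup. So we may assume that $G$ and $G'$ are as in Section~\ref{Sec:Prelim}. The assertion about virtual retracts follows from Theorems~\ref{Thm:Pure} and~\ref{Thm:Retract}.

Suppose that $\bbA(\Lambda)<G$. By Lemma~\ref{Lem:Intermediate}, $\bbA(\Lambda)<\bbA(\Omega)$ for some finite $\Omega<\cP(G)$. Theorem~\ref{Thm:Pure} gives $\Omega<\cP(G')$, and Theorem~\ref{Thm:Retract} gives $\bbA(\Omega)<G'$. Hence $\bbA(\Lambda)<G'$. The converse follows by symmetry.
\end{proof}

\section{Applications to graph braid groups and RAAGs}\label{Sec:GBG}

\subsection{Expanded core graphs and extension graphs}

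Both kinds of graphs sit inside the pure graph. We show that they already contain all of its finite induced subgraphs, using a conjugation trick from \cite{KK13}.

\begin{lemma}\label{Lem:Replace}
Let $\mathcal C$ be a conjugation-invariant induced subgraph of $\cP(G)$. Suppose that for each $t\in\cP(G)$ there is $c\in\mathcal C$ which is adjacent to every neighbor of $t$ but not to $t$. Then $\mathcal C$ and $\cP(G)$ have the same finite induced subgraphs.
\end{lemma}
\begin{proof}
Let $\Omega\subseteq\cP(G)$ be finite, let $t\in\Omega\setminus\mathcal C$, and take $c$ as in the statement. By the proof of Theorem~\ref{Thm:Retract}, we may choose representatives of the vertices of $\Omega\cup\{c\}$ which are the standard generators of a RAAG.

The vertex $tct^{-1}$ lies in $\mathcal C$ and is adjacent to every neighbor of $t$. Suppose that $s\in\Omega$ does not commute with $t$. Then $t^{-1}st$ is a reduced word involving $t\notin\st(c)$, so $s$ does not commute with $tct^{-1}$. Replacing $t$ by $tct^{-1}$ therefore gives an isomorphic induced subgraph with fewer vertices outside $\mathcal C$. We conclude by induction.
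\end{proof}

\begin{theorem}[Criterion in every rank]\label{Thm:Criterion}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\bbA(\Lambda)$ is a virtual retract of $\bbA(\Delta)$ if and only if $\Lambda<\Delta^e$.
\item For $n\ge2$, $\bbA(\Lambda)$ is a virtual retract of $\GBG_n(\Graf)$ if and only if $\Lambda<\EO_n(\Graf)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{Thm:Retract}, it suffices to verify the hypothesis of Lemma~\ref{Lem:Replace} in each case.

(1) If $\pc(t)=x\langle S\rangle x^{-1}$, take $c=xux^{-1}$ for any $u\in S$.

(2) Let $X$ be the universal cover of the discrete configuration space $\UD_n(\Graf)$ of a sufficiently subdivided model, so that $G=\GBG_n(\Graf)$. We use the notation of \cite{AOP26}. A domain $U$ is represented by a convex factor $F_U\subseteq X$ with stabilizer $G_U$, and $\mathcal CU$ is the factored contact graph of $F_U$.

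By \cite[Corollaries~5.2 and~5.4]{AOP26}, the vertices of $\EO_n(\Graf)$ are the nesting-minimal unbounded domains $V$. For each of them, $G_V\cong\mathbb Z$ acts cocompactly on $F_V$, so a generator of $G_V$ is pure. Distinct vertices give groups with no common nontrivial element, and they are adjacent exactly when these groups commute. Thus $\EO_n(\Graf)$ is a conjugation-invariant induced subgraph of $\cP(G)$.

Let $t$ be pure. By \cite[Lemma~4.23 and Proposition~4.24]{AOP26}, a power of $t$ is a product of elements acting on distinct factors $F_U$ of a cubical product, each loxodromic on the corresponding $\mathcal CU$. By purity there is only one such domain $U$. Choose a nesting-minimal unbounded $V\sqsubseteq U$, and let $c$ generate $G_V\le G_U$.

Let $s$ be adjacent to $t$, and let $W$ be a hyperplane cutting $\ell_s$. The gate projection to $F_U$ of a combinatorial hyperplane of $W$ is a factor. It is cut by every hyperplane that cuts $\ell_t$. Proper factors of $F_U$ have bounded image in $\mathcal CU$, so this projection is all of $F_U$. Hence $W$ crosses every hyperplane cutting $F_U$, and $s$ is adjacent to $c$. Since $c$ is not adjacent to itself, this also shows that $c$ is not adjacent to $t$.
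\end{proof}

\begin{corollary}[Groups quasi-isometric to a RAAG]\label{Cor:RAAG}
A virtually compact special group quasi-isometric to $\bbA(\Lambda)$ has $\bbA(\Lambda)$ as a virtual retract. In particular, if $\bbA(\Lambda)$ and $\bbA(\Delta)$ are quasi-isometric, then $\Lambda<\Delta^e$ and $\Delta<\Lambda^e$.
\end{corollary}

\begin{corollary}[Expanded core graphs]\label{Cor:Core}
If $\GBG_n(\Graf)$ and $\GBG_m(\Graf')$ are quasi-isometric, then $\EO_n(\Graf)$ and $\EO_m(\Graf')$ have the same finite induced subgraphs.
\end{corollary}

Both corollaries follow by combining Theorems~\ref{Thm:Main} and~\ref{Thm:Criterion}. Theorem~\ref{Thm:Main} also turns the subgroup results of \cite{AOP26} into geometric ones. A virtually compact special group that contains a RAAG with non-bipartite defining graph is not quasi-isometric to any graph $2$-braid group, by \cite[Theorem~1.3]{AOP26}. Likewise, whether $\Graf$ satisfies the cycle condition of \cite[Theorem~1.4]{AOP26} depends only on the quasi-isometry type of $\GBG_2(\Graf)$.

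\subsection{Particle number}

\begin{corollary}[Particle number]\label{Cor:Chromatic}
For a finite graph $\Lambda$ and $n\ge1$, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\chi(\Lambda)\le n$;
\item $\bbA(\Lambda)$ is a virtual retract of some graph $n$-braid group;
\item $\bbA(\Lambda)$ is a virtual retract of a virtually compact special group that is quasi-isometric to a graph $n$-braid group.
\end{enumerate}
\end{corollary}
\begin{proof}
Conditions (2) and (3) are equivalent by Theorem~\ref{Thm:Main}. The graph $1$-braid groups are the finitely generated free groups, so we may assume that $n\ge2$.

If $\chi(\Lambda)\le n$, then the halo graphs of Sabalka \cite{Sab07} give a graph $\Graf$ with $\Lambda<\EO_n(\Graf)$; see the proofs of \cite[Proposition~5.11 and Corollary~5.13]{AOP26}. Theorem~\ref{Thm:Criterion} now gives (2).

Conversely, the universal cover $X$ of $\UD_n(\Graf)$ also covers a component of the ordered discrete configuration space. So each edge of $X$ moves one of $n$ numbered particles. All edges dual to a given hyperplane move the same particle, and crossing hyperplanes move different particles. Color each vertex $t$ of $\cP(\GBG_n(\Graf))$ by the particle of some hyperplane cutting $\ell_t$. Adjacent vertices have orthogonal axes, so this is a proper $n$-coloring. By Theorem~\ref{Thm:Retract}, (2) implies (1).
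\end{proof}

\begin{thebibliography}{AGM25}

\bibitem[AGM25]{AGM25} C.~Abbott, A.~Genevois and E.~Mart\'inez-Pedroza, \emph{Homotopy types of complexes of hyperplanes in quasi-median graphs and applications to right-angled Artin groups}, arXiv:2503.08411.

\bibitem[AO26]{AO26} B.~H.~An and S.~Oh, \emph{Cubical structures and the large-scale geometry of graph braid groups}, arXiv:2602.15636.

\bibitem[AOP26]{AOP26} B.~H.~An, S.~Oh and J.~Park, \emph{Hierarchical geometry and right-angled Artin groups in graph braid groups}, arXiv:2609.06589.

\bibitem[BBP26]{BBP26} S.~Bader, O.~Bensaid and H.~Petyt, \emph{Quasiisometric embeddings between right-angled Artin groups: flexibility}, arXiv:2605.13314.

\bibitem[BHS21]{BHS21} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[BKS08]{BKS08} M.~Bestvina, B.~Kleiner and M.~Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. \textbf{12} (2008).

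\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CR16]{CR16} M.~Casals-Ruiz, \emph{Embeddability and quasi-isometric classification of partially commutative groups}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[CDK13]{CDK13} M.~Casals-Ruiz, A.~Duncan and I.~Kazachkov, \emph{Embeddings between partially commutative groups: two counterexamples}, J. Algebra \textbf{390} (2013).

\bibitem[CW04]{CW04} J.~Crisp and B.~Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. \textbf{4} (2004).

\bibitem[Fio24]{Fio24} E.~Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. \textbf{28} (2024).

\bibitem[Gen26]{Gen26} A.~Genevois, \emph{Polynomial hyperbolicity and products of free groups}, arXiv:2605.20419.

\bibitem[HW08]{HW08} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

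\bibitem[Hua17a]{Hua17a} J.~Huang, \emph{Top-dimensional quasiflats in $\CAT(0)$ cube complexes}, Geom. Topol. \textbf{21} (2017).

\bibitem[Hua17b]{Hua17b} J.~Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. \textbf{21} (2017).

\bibitem[HKS1]{HKS1} J.~Huang, B.~Kleiner and S.~Stadler, \emph{Morse quasiflats I}, J. Reine Angew. Math. \textbf{784} (2022); arXiv:1911.04656.

\bibitem[HKS2]{HKS2} J.~Huang, B.~Kleiner and S.~Stadler, \emph{Morse quasiflats II}, Adv. Math. \textbf{425} (2023); arXiv:2003.08912.

\bibitem[KK13]{KK13} S.-h.~Kim and T.~Koberda, \emph{Embedability between right-angled Artin groups}, Geom. Topol. \textbf{17} (2013).

\bibitem[MO15]{MO15} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. \textbf{362} (2015).

\bibitem[Oh22]{Oh22} S.~Oh, \emph{Quasi-isometry invariants of weakly special square complexes}, Topology Appl. \textbf{307} (2022).

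\bibitem[OP26]{OP26} S.~Oh and J.~Park, \emph{From algebraic orthogonality to RAAG embedding obstructions in hierarchically hyperbolic groups}, arXiv:2608.09535.

\bibitem[RR05]{RR05} D.~Rattaggi and G.~Robertson, \emph{Abelian subgroup structure of square complex groups and arithmetic of quaternions}, J. Algebra \textbf{286} (2005).

\bibitem[Rey23]{Rey23} E.~Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. \textbf{27} (2023).

\bibitem[Sab07]{Sab07} L.~Sabalka, \emph{Embedding right-angled Artin groups into graph braid groups}, Geom. Dedicata \textbf{124} (2007).

\bibitem[Ser89]{Ser89} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra \textbf{126} (1989).

\end{thebibliography}
\end{document}
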